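\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\tT}{\widetilde\Theta}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Equilibrium measures on K\"ahler manifolds]{Equilibrium measures for H\"older potentials of holomorphic maps on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a surjective holomorphic self-map of a compact K\"ahler manifold. Assume that its action on cohomology has a simple dominant eigenvalue, and let $\delta$ be the modulus of the next one. We prove that every H\"older potential $g$ with $P(g)-\sup g>\log\delta$ has a unique equilibrium state, and that this measure is K-mixing. The map need not be invertible, and nothing is assumed about its critical set. The result covers automorphisms in any dimension, and all endomorphisms of $\mathbb P^k$ of degree $d\geqslant2$, for which the threshold $(k-1)\log d$ is sharp. The proof adapts a scheme used by Carrand for Sinai billiards: a growth lemma shows that degenerate pieces have small pressure, and this leads to supermultiplicativity and exact exponential growth of weighted volumes.
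\end{abstract}
\maketitle

\section{Introduction}

\subsection{Holomorphic maps and equilibrium states}

This paper is about the thermodynamic formalism of holomorphic dynamics in several variables. Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k$, and let $f:X\to X$ be holomorphic and surjective. The pressure of a continuous potential $g$ is $P(g)=\sup_\mu\,(h_\mu(f)+\int g\,d\mu)$, where $\mu$ ranges over the invariant probability measures. An equilibrium state is a measure attaining this supremum. Since $f$ is $C^\infty$, equilibrium states exist by Newhouse's theorem \cite{Ne}. The problem is their uniqueness, because $f$ is in general not hyperbolic and may have critical points.

The dynamical degree $\lambda_q$ is the spectral radius of $f^*$ on $H^{q,q}(X)$. By Gromov and Yomdin \cite{Gr1,Yo}, the topological entropy is $\log\lambda$, where $\lambda=\max_q\lambda_q$. We assume throughout that $f$ has \emph{simple action on cohomology}: $\lambda$ is a simple eigenvalue of $f^*$ on $\bigoplus_qH^{q,q}(X)$, and all the other eigenvalues have smaller modulus. We call $\delta\in[1,\lambda)$ the largest of these moduli, and $p\geqslant1$ the index with $\lambda_p=\lambda$. This standard assumption holds for endomorphisms of $\mathbb P^k$ of degree $d\geqslant2$, with $\delta=d^{k-1}$, and more generally when the topological degree $\lambda_k$ exceeds the other $\lambda_q$. It holds for surface automorphisms of positive entropy, with $\delta=1$, and, by \cite{Tr}, for all automorphisms of threefolds with $\lambda_1\neq\lambda_2$.

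For $g=0$, uniqueness is due to Briend and Duval \cite{BrD} on $\mathbb P^k$. For automorphisms it comes from the work of Cantat \cite{Can}, Dinh and Sibony \cite{DS}, and De Th\'elin and Dinh \cite{dTD}; see \cite{LZ} for recent work on meromorphic maps. For rational maps of $\mathbb P^1$, Denker and Urba\'nski \cite{DU} and Przytycki \cite{Pr} treated all H\"older potentials with $P(g)>\sup g$.

In higher dimension, the results for nonconstant potentials need further hypotheses. On $\mathbb P^k$, the papers \cite{UZ,SUZ} deal with potentials of small oscillation, under a regularity condition on the exceptional set of $f$. Bianchi and Dinh \cite{BiD1,BiD2} proved uniqueness, and a spectral gap, when $\sup g-\inf g<\log d$ and the local degrees of $f^n$ grow subexponentially. The latter condition excludes all maps with a periodic critical point and all polynomial maps. For automorphisms of surfaces, one may approach the problem through homoclinic classes as in \cite{BCS}. For automorphisms in dimension three or more, we know of no general uniqueness theorem for nonconstant potentials, although the supports of measures of large entropy were recently studied in \cite{BBR} (see also \cite{BH}).

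\medskip
Our approach comes from billiards. Building on Baladi and Demers \cite{BD}, Carrand \cite{Car} constructed equilibrium states for Sinai billiards when $P(g)-\sup g$ exceeds a constant measuring the effect of the singularities, under an additional condition of \emph{small singular pressure}. His key idea is that the short pieces created by the singularities then carry little weight, so that thermodynamic sums are supermultiplicative and grow at an exact exponential rate. We apply this idea to weighted families of $p$-dimensional complex varieties. Such a family counts as short when fewer than $p$ of its directions grow, and $\log\delta$ bounds the entropy of short families.

\subsection{Statement of main results -- Organization of the paper}

Write $\omega_j=(f^j)^*\omega$ and $S_ng=\sum_{j<n}g\circ f^j$. The role of thermodynamic sums is played by the weighted volumes
\[
Z_n=\int_Xe^{S_ng}\,\omega^{k-p}\wedge\omega_n^p .
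\]

\begin{theorem}\label{main}
Assume that $f$ has simple action on cohomology. If $g$ is a H\"older potential such that $P(g)-\sup g>\log\delta$, then:
\begin{enumerate}
\item[(i)] there is $C>0$ such that $C^{-1}e^{nP(g)}\leqslant Z_n\leqslant Ce^{nP(g)}$ for all $n$;
\item[(ii)] $g$ has a unique equilibrium state $\mu_g$;
\item[(iii)] $\mu_g$ is K-mixing, that is, its natural extension is a K-system;
\item[(iv)] $\mu_g$ is the limit of the measures $\frac1{nZ_n}\sum_{j<n}f^j_*\big(e^{S_ng}\,\omega^{k-p}\wedge\omega_n^p\big)$.
\end{enumerate}
\end{theorem}

Since $P(g)\geqslant\log\lambda+\inf g$, the hypothesis holds whenever $\sup g-\inf g<\log(\lambda/\delta)$. In particular:

\begin{corollary}\label{corPk}
Let $f$ be any endomorphism of $\mathbb P^k$ of degree $d\geqslant2$. A H\"older potential has a unique equilibrium state, which is K-mixing, if $P(g)-\sup g>(k-1)\log d$, and so if $\sup g-\inf g<\log d$.
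\end{corollary}

Both bounds are sharp (Remark~\ref{sharp}). Unlike \cite{BiD2}, we do not obtain a rate of mixing. Theorem~\ref{main} will follow from Propositions~\ref{exact}, \ref{diff} and~\ref{unique}.

Section~\ref{sgrowth} contains the growth and fragmentation lemmas, which are proved by the $dd^c$-method of Dinh and Sibony. In Section~\ref{snorm} we learn to cut and to glue orbits at a bounded cost, by regularizing the diagonal of $X\times X$. The simplicity of $\lambda$ replaces there the mixing of the SRB measure used in \cite{BD,Car}. In Section~\ref{spressure} we relate $Z_n$ to the pressure and prove supermultiplicativity. The analogue of small singular pressure is not assumed, but deduced from the pressure gap, as was done by other means in \cite{BCD} for multiples of the free flight time. Section~\ref{smeasure} proves uniqueness, by the classical domain wall argument against phase coexistence in dimension one, and K-mixing, by an argument of Ledrappier \cite{Le}.

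\section{Growth Lemma and Fragmentation Lemmas}\label{sgrowth}

This section introduces weighted pieces, and shows that the terms in which the number of growing directions is not $p$ are exponentially small.

\subsection{Conventions}

After adding a constant to $g$, we may assume that $\sup g<0$ and $P:=P(g)>\log\delta$. Fix numbers
\[
\delta<\tau<\rho<\rho_1<\rho_2<e^P\leqslant\lambda,
\]
and $\ve>0$ with $\delta e^{(k+2)\ve}\leqslant\tau$. Let $\vartheta$ be a H\"older exponent of $g$. A sequence of potentials $(g_j)_{j\in\mathbb Z}$ is \emph{admissible} if $g_j\leqslant0$ and $\|g_j\|_{C^\vartheta}\leqslant\|g\|_{C^\vartheta}+1$ for all $j$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $X,\omega,f,g$ and the numbers just fixed. They do not depend on the admissible sequence or on the pieces below.

A \emph{positive product} of degree $q$ is a wedge product of $q$ smooth closed semipositive $(1,1)$-forms. Integrals of such products are monotone in each factor. At each point of $X$, a $(q,q)$-form $u$ is a combination of a bounded number of products of semipositive forms $\leqslant\omega$, with coefficients $O(\|u\|_\infty)$. So it can be replaced by $C\|u\|_\infty\omega^q$ in upper bounds. We denote by $\cH^q$ the space of real harmonic $(q,q)$-forms, and by $F$ the action of $f^*$ on it.

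\begin{lemma}\label{mixed}
If $j=\max(j_1,\dots,j_k)$ is attained by at least $p+1$ of the indices $j_i\geqslant0$, then $\int\omega_{j_1}\wedge\dots\wedge\omega_{j_k}\lesssim(\delta e^\ve)^j$.
\end{lemma}

\begin{proof}
The class of this form is obtained from that of $\omega^{p+1}$ by at most $k$ multiplications by $\omega$ and $j$ applications of $f^*$. The latter take place in spaces $H^{q,q}$ with $q>p$, where the spectral radius is at most $\delta$.
\end{proof}

\subsection{Growth Lemma}

\begin{definition}
A \emph{piece} is a tuple $R=(Y,\sigma,W,\Omega,\Gamma)$, where $Y$ is a compact complex manifold of dimension at least $p$, the map $\sigma:Y\to X$ is holomorphic, $\Gamma$ is a positive product of degree $\dim Y-p$, the $(1,1)$-form $\Omega$ is smooth, closed and semipositive, and $W=e^\Phi$ is a smooth function with
\begin{equation}\label{piece}
\sigma^*\omega\leqslant\Omega,\qquad\pm dd^c\Phi\leqslant\Omega,\qquad d\Phi\wedge d^c\Phi\leqslant\Omega .
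\end{equation}
Its \emph{size} is $|R|=\int_YW\,\Omega^p\wedge\Gamma$. For a $(p,p)$-form $\Theta$ on $X$ we put $\langle R,\Theta\rangle=\int_YW\sigma^*\Theta\wedge\Gamma$.
\end{definition}

Since $-\Omega\leqslant W^{-1}dd^cW\leqslant2\Omega$, Stokes' formula gives, for a smooth $(q-1,q-1)$-form $u$ on $X$ and a positive product $\Gamma'$ of degree $p-q$ on $Y$,
\begin{equation}\label{ibp}
\Big|\int W\,dd^c\big((f^i\sigma)^*u\big)\wedge\Gamma'\wedge\Gamma\Big|\lesssim\|u\|_\infty\int W\,\Omega\wedge\sigma^*\omega_i^{q-1}\wedge\Gamma'\wedge\Gamma .
\end{equation}

\begin{lemma}[Growth Lemma]\label{growth}
There is a linear form $\pi$ on $\cH^p$, with $\pi(\omega^p)=1$, such that the following holds for every piece $R$ and every $l\geqslant0$.
\begin{enumerate}
\item[a)] If $r<p$ and $0\leqslant j_1,\dots,j_r\leqslant l$, then
\[
\int W\sigma^*(\omega_{j_1}\wedge\dots\wedge\omega_{j_r})\wedge\Omega^{p-r}\wedge\Gamma\lesssim(\delta e^\ve)^l|R| .
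\]
\item[b)] There is a number $0\leqslant c(R)\lesssim|R|$, independent of $l$, such that
\[
\langle R,f^{l*}e\rangle=\lambda^l\pi(e)c(R)+O(\tau^l\|e\|\,|R|),\qquad e\in\cH^p .
\]
\item[c)] The piece $R^l=(Y,f^l\sigma,W,\Omega+\sigma^*\omega_l,\Gamma)$ has size $|R^l|\lesssim\lambda^l|R|$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $a_r(l)|R|$ be the maximum of the integrals in question, so that $a_0(l)=1$. Let $s_i$ be the number of indices equal to $i$, and let $\Pi_{<i}$ be the product of the factors $\omega_{j_q}$ with $j_q<i$. Starting from $h_{l+1}=1$, use the $dd^c$-lemma to write, for $i=l,\dots,0$,
\[
f^*h_{i+1}\wedge\omega^{s_i}=h_i+dd^cu_i,\qquad h_i\text{ harmonic},\quad\|u_i\|_\infty\lesssim\|h_{i+1}\| .
\]
The bound on $u_i$ holds because $u_i$ can be chosen linear in $h_{i+1}$. All the $h_i$ have degree at most $r<p$. Hence $\|h_i\|\lesssim\kappa^{l-i}$, where $\kappa=\delta e^{\ve/2}$. Telescoping,
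\[
\omega_{j_1}\wedge\dots\wedge\omega_{j_r}=h_0+\sum_{i\leqslant l}dd^c(f^{i*}u_i)\wedge\Pi_{<i} .
\]
By \eqref{ibp}, $a_r(l)\lesssim\kappa^l+\sum_{i\leqslant l}\kappa^{l-i}a_{r-1}(i)$. By induction, $a_r(l)\lesssim(l+1)^r\kappa^l$.

b) On $\cH^p$ we have $F^l=\lambda^l\Pi+O((\delta e^\ve)^l)$, where $\Pi$ has rank one. For harmonic $e,e'$ of norm one, $|\int f^{l*}e\wedge e'|\lesssim\int\omega_l^p\wedge\omega^{k-p}$. Therefore
\begin{equation}\label{deg}
\int\omega_l^p\wedge\omega^{k-p}\asymp\lambda^l ,
\end{equation}
and $e_0=\Pi\omega^p$ is nonzero. Define $\pi$ by $\Pi e=\pi(e)e_0$. Write $f^*e=Fe+dd^cu(e)$ with $u$ linear, and put $r_i(e)=\langle R,dd^cf^{i*}u(e)\rangle$. Then
\[
\langle R,f^{l*}e\rangle=\langle R,F^le\rangle+\sum_{i<l}r_i(F^{l-1-i}e),
\]
and $\|r_i\|\lesssim(\delta e^\ve)^i|R|$ by \eqref{ibp} and a). The formula follows, with $c(R)=\langle R,e_0\rangle+\sum_{i\geqslant0}\lambda^{-1-i}r_i(e_0)$. Taking $e=\omega^p$ shows that $c(R)\geqslant0$.

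c) Expand $(\Omega+\sigma^*\omega_l)^p$ and use a) and b).
\end{proof}

\subsection{Fragmentation Lemmas}

Fix an admissible sequence. For $a\leqslant b$, put
\[
\Theta(a,b)=\exp\Big(\sum_{a\leqslant j<b}g_j\circ f^{j-a}\Big)\,\omega_{b-a}^p,\qquad Z(a,b)=\int\omega^{k-p}\wedge\Theta(a,b),
\]
and $A(a,b)=\sup\langle R,\Theta(a,b)\rangle/|R|$, the supremum being over all pieces of positive size. It is finite, since $\omega_{b-a}$ is bounded by a multiple of $\omega$. With $i$ ranging over $[0,b-a]$, we also put
\begin{gather*}
Z^-(a,b)=\max_i\rho^iZ(a,b-i),\qquad Z^+(a,b)=\max_i\rho^iZ(a+i,b),\\
A^+(a,b)=\max_i\rho^iA(a+i,b).
\end{gather*}

Mollifying $g_j$ at scale $e^{-\ve i/6}$ gives smooth functions $g_j^{[i]}$ with
\[
\|g_j-g_j^{[i]}\|_\infty\lesssim e^{-\vartheta\ve i/6},\qquad\|g_j^{[i]}\|_{C^2}\lesssim e^{\ve i/3}.
\]
We shall take for $i$ the distance in time to one end of the orbit. The errors are then summable, so the weight only changes by a bounded factor.

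Let $R_0=(X,f^s,1,\omega_s,\Gamma)$ be a piece with constant weight. Its \emph{evolution} is $R_0(a,b)=(X,f^{s+b-a},W,\Omega,\Gamma)$, where
\[
W=\exp\sum_{a\leqslant j<b}g_j^{[b-j]}\circ f^{s+j-a},\qquad\Omega=C_1\sum_{a\leqslant j\leqslant b}e^{\ve(b-j)}\omega_{s+j-a}.
\]
For a large fixed $C_1$, the Cauchy--Schwarz inequality shows that \eqref{piece} holds. When $s=0$ and $\Gamma=\omega^{k-p}$ we simply write $R(a,b)$. Thus $\langle R(a,b),\Theta(b,d)\rangle\asymp Z(a,d)$ for $a\leqslant b\leqslant d$.

\begin{lemma}\label{past}
We have $|R_0(a,b)|\lesssim\max_{0\leqslant i\leqslant b-a}\rho^i\langle R_0,\Theta(a,b-i)\rangle$. In particular, $|R(a,b)|\lesssim Z^-(a,b)$.
\end{lemma}

\begin{proof}
Write $v_b=|R_0(a,b)|$ and $z_b=\langle R_0,\Theta(a,b)\rangle$. Expand $\Omega^p$, and group the terms according to the earliest time $b-i$ occurring in them. There are at most $(i+1)^p$ such terms, with coefficients $O(e^{p\ve i})$. Since $g_j\leqslant0$, we may discard the weights from time $b-i$ on. Lemma~\ref{growth}\,a), applied to $R_0(a,b-i)$ with $r=p-1$, bounds the group by $O(\tau^iv_{b-i})$. Bounding each factor pointwise by a multiple of the earliest one, the group is also at most $C(i)z_{b-i}$. So, for any $i_0$,
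\[
v_b\leqslant C(i_0)\max_i\rho^iz_{b-i}+C(\tau/\rho)^{i_0}\max_i\rho^iv_{b-i}.
\]
Choose $i_0$ with $C(\tau/\rho)^{i_0}\leqslant1/2$. Apply the inequality at all times $b-i$, multiply by $\rho^i$, take the maximum, and absorb the last term.
\end{proof}

A \emph{regularization} of $\Theta(0,m)$ is a form $\tT=W^+\omega_m^p$, with $W^+=e^{\Phi^+}$ smooth, such that $|\Phi^+-\sum_{j<m}g_j\circ f^j|\leqslant C_1$ and
\[
\pm dd^c\Phi^+\leqslant\Omega^+,\qquad d\Phi^+\wedge d^c\Phi^+\leqslant\Omega^+,\qquad\text{where }\ \Omega^+=C_1\sum_{j=0}^me^{\ve j}\omega_j .
\]
The choice $\Phi^+=\sum_{j<m}g_j^{[j]}\circ f^j$ gives one. We write $\Omega^+_{\geqslant l}$ and $\Omega^+_{<l}$ for the partial sums of $\Omega^+$. Regularizations of $\Theta(a,b)$ are defined by shifting time.

\begin{lemma}\label{future}
We have $\int W^+(\Omega^+)^{k-p}\wedge\omega_m^p\lesssim A^+(0,m)$. If $p<k$, then for all $l\geqslant0$
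\[
\int W^+\,\Omega^+_{\geqslant l}\wedge(\Omega^+)^{k-p-1}\wedge\omega_m^p\lesssim\sum_{l\leqslant j\leqslant m}\tau^jA(j,m).
\]
\end{lemma}

\begin{proof}
Consider a term $\Gamma=\omega_{j_1}\wedge\dots\wedge\omega_{j_{k-p}}$ of the expansion, and let $j=\max j_i\geqslant l$. The piece $(X,f^j,1,\omega_j,\Gamma)$ has size $O((\delta e^\ve)^j)$ by Lemma~\ref{mixed}. Discarding the weights before time $j$, we get $\int W^+\Gamma\wedge\omega_m^p\lesssim(\delta e^\ve)^jA(j,m)$. There are at most $(j+1)^k$ terms with a given $j$, with coefficients $O(e^{k\ve j})$. This proves the second claim, and the first is its case $l=0$. If $p=k$, the first claim reads $Z(0,m)\lesssim A^+(0,m)$, which is clear.
\end{proof}

When $p=k$, a product containing both $\Omega^+$ and $\omega_m^k$ vanishes, and the corresponding terms are absent from the estimates below.

\section{Norm Estimates: Cutting and Gluing}\label{snorm}

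The two results of this section say that an orbit can be cut at a bounded cost, and that two orbits can be joined across a gap of bounded length.

\begin{proposition}[Cutting]\label{cut}
We have $A^+(a,b)\lesssim Z^+(a,b)$. Consequently, $Z(a,d)\lesssim Z^-(a,b)Z^+(b,d)$ for $a\leqslant b\leqslant d$.
\end{proposition}

\begin{proposition}[Gluing]\label{glue}
Let $\tT$ be a regularization of $\Theta(0,m)$, and write $Z^+=Z^+(0,m)$. There is a number $0\leqslant c'(\tT)\lesssim Z^+$ such that
\begin{equation}\label{G2}
\int\omega^{k-p}\wedge f^{l*}\tT=\lambda^lc'(\tT)+O(\tau^lZ^+).
\end{equation}
Moreover, there are $\kappa_0>0$ and $\ve_l\to0$, independent of the sequence, of $m$ and of $\tT$, such that for every piece $R$
\begin{equation}\label{G3}
\big|\lambda^{-2l}\langle R,f^{2l*}\tT\rangle-\kappa_0\,c(R)\,c'(\tT)\big|\leqslant\ve_l\,|R|\,Z^+ .
\end{equation}
\end{proposition}

\subsection{Regularization of the diagonal}

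Denote points of $X\times X$ by $(y,x)$, and put $\hat\omega=\omega(y)+\omega(x)$. We may assume that the injectivity radius of $X$ exceeds $1$. Fix a smooth function $\varrho$ on $X\times X$, equal to $d(y,x)^2$ near the diagonal and positive off it. Near the diagonal we use holomorphic coordinates $(z,w)$, where $z$ and $z+w$ represent $y$ and $x$ in a chart from a finite atlas.

For each integer $t\geqslant1$, let $\gamma_t$ be a Hermitian form on $X\times X$, uniformly comparable to
\[
|dz|^2+\frac{|dw|^2}{|w|^2+e^{-2t}}
\]
near the diagonal and to $\hat\omega$ elsewhere. It exists because a change of chart alters this expression only by a bounded factor. We have $\varrho=h_z(w,\bar w)+O(|w|^3)$, with $h_z$ Hermitian. Hence the differential and the $dd^c$ of $\log(\varrho+e^{-2t})$ are bounded with respect to $\gamma_t$.

Let $C_0\geqslant1$ be such that $e^{\ve j}\|\omega_j\|_{C^1}\lesssim e^{C_0j}$. Comparing $\omega_j$ at $z$ and at $z+w$ gives, on all of $X\times X$,
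\begin{equation}\label{lip}
\omega_j(x)\leqslant2\omega_j(y)+Ce^{C_0j}(\varrho+e^{-2t})^{1/2}\gamma_t .
\end{equation}
Given a holomorphic map $\sigma:Y\to X$, we pull objects back from $X\times X$ to $Y\times X$ by $\sigma\times\mathrm{id}$, without changing their names.

\begin{lemma}\label{beta}
There are K\"ahler forms $\beta_t\geqslant\gamma_t$ on $X\times X$ with the following property. Let $Y$ be compact, let $\widetilde\Omega\geqslant\hat\omega$ be a smooth closed form on $Y\times X$, and let $\Psi$ be smooth with $dd^c\Psi\geqslant-\widetilde\Omega$. Then, for $r\leqslant2k$ and every positive product $\Gamma'$ of complementary degree,
\[
\int e^\Psi\beta_t^r\wedge\Gamma'\lesssim t^{2r}\int e^\Psi\,\widetilde\Omega^r\wedge\Gamma' .
\]
\end{lemma}

\begin{proof}
Let $u=\log(\varrho+e^{-2t})+2t+1$, so that $1\leqslant u\lesssim t$. We estimate from below $dd^c(u^2/2)=u\,dd^cu+du\wedge d^cu$. Put $\gamma^w=|dw|^2/(|w|^2+e^{-2t})$. Near the diagonal, the $ww$-block of this form is a constant multiple of $uP_0+P_1+O(t|w|)\gamma^w$, where
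\[
P_1=\frac{|h_z(dw,\bar w)|^2}{(h_z(w,\bar w)+e^{-2t})^2},\qquad P_0=\frac{h_z(dw,d\bar w)}{h_z(w,\bar w)+e^{-2t}}-P_1\geqslant0 .
\]
Thus $uP_0+P_1\geqslant P_0+P_1\gtrsim\gamma^w$. The other blocks are $O(t)$ with respect to $\gamma_t$. So
\[
dd^c(u^2)\geqslant c\,\gamma^w-Ct|w|\gamma^w-Ct^2|dz|^2 .
\]
The middle term is at most $c\gamma^w/2$ if $|w|\leqslant c/(2Ct)$, and is $O(t^2)|dw|^2$ otherwise. Away from the diagonal, $dd^c(u^2)=O(t)$. Hence, for suitable constants and $\chi=C'u^2$, the form $\beta_t=C''t^2\hat\omega+dd^c\chi$ dominates $\gamma_t$, and $|\chi|\lesssim t^2$.

Now put $\Psi'=\Psi+\chi/t^2$. Then $e^{\Psi'}\asymp e^\Psi$ and $t^2dd^c\Psi'\geqslant\beta_t-Ct^2\widetilde\Omega$. For any positive product $\Gamma''$ of the right degree, Stokes' formula gives
\[
\int e^{\Psi'}dd^c\Psi'\wedge\Gamma''=-\int e^{\Psi'}d\Psi'\wedge d^c\Psi'\wedge\Gamma''\leqslant0 .
\]
So the factors $\beta_t$ can be replaced by $Ct^2\widetilde\Omega$, one at a time.
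\end{proof}

Use the exponential map to identify a neighbourhood of the diagonal with the unit disc bundle of $TX$. Let $\Delta_0$ be a Thom form with compact support there, and let $\Delta_t$ be its pull-back under the fibre dilation by $e^t$. Cartan's formula gives $\Delta_1-\Delta_0=d\xi_0$, with $\xi_0$ compactly supported in the disc bundle. After dilating, $\Delta_{t+1}-\Delta_t=d\xi_t$, where $\xi_t$ is supported in $N_t=\{d(y,x)\leqslant e^{-t}\}$ and is bounded with respect to $\gamma_t$, uniformly in $t$.

Let $R$ be a piece and let $\tT=W^+\omega_m^p$ be a regularization of $\Theta(0,m)$. On $Y\times X$, put $\Sigma=\Gamma\wedge\omega_m^p(x)$, which has bidimension $(k,k)$, and
\[
J_t=\int WW^+\,\Sigma\wedge\Delta_t ,
\]
where $W$ depends on the first variable and $W^+$ on the second. Then $J_t\to\langle R,\tT\rangle$ as $t\to\infty$. By Stokes' formula, $J_{t+1}-J_t=-\int WW^+d(\Phi+\Phi^+)\wedge\xi_t\wedge\Sigma$.

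At each point, wedging with $\Sigma$ is a sum of restrictions to $k$-dimensional complex subspaces. On such a subspace, for a real $1$-form $d\Psi$,
\[
|d\Psi\wedge\xi_t|^2\lesssim\beta_t^k\cdot(d\Psi\wedge d^c\Psi\wedge\beta_t^{k-1}).
\]
This is clear if $\beta_t$ is nondegenerate there, and follows in general by approximation. Therefore, if $\Xi\geqslant d\Phi\wedge d^c\Phi+d\Phi^+\wedge d^c\Phi^+$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|J_{t+1}-J_t|^2\lesssim M_t\,E_t(\Xi),
\end{equation}
where
\[
M_t=\int WW^+\beta_t^k\wedge\Sigma,\qquad E_t(\Xi)=\int_{N_t}WW^+\,\Xi\wedge\beta_t^{k-1}\wedge\Sigma .
\]

Write $A^+=A^+(0,m)$, and apply Lemma~\ref{beta} with $\widetilde\Omega=\Omega+\Omega^+$. For reasons of degree, a nonzero term has exactly $p$ factors coming from $Y$ besides $\Gamma$, and $k-p$ coming from $X$ besides $\omega_m^p$. So Lemma~\ref{future} yields
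\begin{equation}\label{Mt}
M_t\lesssim t^{2k}|R|A^+,\qquad E_t(\Omega^+_{\geqslant l})\lesssim t^{2k}|R|\sum_{j\geqslant l}\tau^jA(j,m).
\end{equation}
The restriction to $N_t$ is not used in these bounds.

\begin{lemma}\label{scales}
There is $a_0>0$ such that $|J_{t+1}-J_t|\lesssim e^{-a_0t}|R|A^+$ for all $t\geqslant1$.
\end{lemma}

\begin{proof}
Let $\theta=\tau/\rho<1$ and $l=\lfloor t/(2C_0)\rfloor$. The main step is the bound
\begin{equation}\label{E0}
E_t(\Omega)\lesssim t^{4k}(\theta^l+e^{-t/2})|R|A^+ .
\end{equation}
The reason is that $E_t(\Omega)$ pairs $\tT$ with a short piece: one of its $p$ directions has length $e^{-t}$, and cannot grow during the next $l$ iterates.

Let $G=(1+e^{2t}\varrho)^{-k/2}\leqslant1$. We have $G\gtrsim1$ on $N_t$, and the differential and the $dd^c$ of $\log G$ are bounded with respect to $\beta_t$. By \eqref{lip},
\begin{equation}\label{Glip}
G^{1/k}\omega_j(x)\lesssim\sigma^*\omega_j+e^{-t/2}\beta_t,\qquad0\leqslant j\leqslant l .
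\end{equation}
Suppose first that $l\leqslant m$. For a suitable constant $C$,
\[
R'=\big(Y\times X,\ f^l\circ\mathrm{pr}_X,\ WG,\ C(\Omega+\beta_t+\omega_l(x)),\ \Gamma\wedge\Omega\wedge\beta_t^{k-1}\big)
\]
is a piece. Discarding the weights before time $l$, we get
\[
E_t(\Omega)\lesssim\langle R',\Theta(l,m)\rangle\leqslant\rho^{-l}A^+|R'| .
\]
Use \eqref{Glip}, and then Lemma~\ref{beta} with $\Psi=\Phi$ and $\widetilde\Omega=\Omega+\omega(x)$. In the resulting expansion, exactly $k$ factors must be $\omega(x)$. Hence
\begin{align*}
|R'|&\lesssim\int W(\Omega+\beta_t+\sigma^*\omega_l)^p\wedge\Omega\wedge\beta_t^{k-1}\wedge\Gamma\\
&\lesssim t^{4k}\int_YW(\Omega+\sigma^*\omega_l)^{p-1}\wedge\Omega\wedge\Gamma\lesssim t^{4k}\tau^l|R|,
\end{align*}
by Lemma~\ref{growth}\,a). This gives \eqref{E0}. If instead $m<l$, then \eqref{Glip} gives
\[
E_t(\Omega)\lesssim\int W(\sigma^*\omega_m+e^{-t/2}\beta_t)^p\wedge\Omega\wedge\beta_t^{k-1}\wedge\Gamma .
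\]
Since $\sigma^*\omega_m^p\wedge\Omega\wedge\Gamma=0$ on $Y$, every nonzero term contains a factor $e^{-t/2}\beta_t$. The same computation bounds the integral by $O(e^{-t/2}t^{4k}\tau^m|R|)$. As $A^+\geqslant\rho^mA(m,m)\gtrsim\rho^m$, we obtain \eqref{E0} again.

Now take $\Xi=\Omega+\Omega^+$, and let $l'=\lfloor a_1t\rfloor$ for some $a_1>0$. By \eqref{lip} with $j=0$, we have $\Omega+\Omega^+_{<l'}\lesssim e^{C_0l'}(\Omega+e^{-t}\beta_t)$ on $N_t$. Together with \eqref{Mt} and \eqref{E0}, this gives
\[
E_t(\Xi)\lesssim t^{4k}\big(e^{C_0l'}(\theta^l+e^{-t/2})+\theta^{l'}\big)|R|A^+ .
\]
For $a_1$ small enough, the factor in front of $|R|A^+$ decays exponentially in $t$. We conclude by \eqref{CS} and \eqref{Mt}.
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition~\ref{cut}]
Since $\Delta_t$ is a smooth form on $X\times X$, we have $|J_t|\leqslant C(t)|R|Z(0,m)$. Summing Lemma~\ref{scales} over the scales $\geqslant t$, we find
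\[
A(0,m)\leqslant C(t)Z(0,m)+Ce^{-a_0t}A^+(0,m).
\]
Fix $t$ with $Ce^{-a_0t}\leqslant1/2$. Apply this inequality to each interval $[i,m]$, multiply by $\rho^i$, and take the maximum over $i$. We get $A^+(0,m)\leqslant C(t)Z^+(0,m)+\frac12A^+(0,m)$. As $A^+(0,m)$ is finite, the first claim follows. For the second, write $Z(a,d)\lesssim|R(a,b)|\,A(b,d)$ and use Lemma~\ref{past}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{glue}]
The form $f^{l*}\tT$ is a regularization for the admissible sequence obtained by inserting $l$ zero potentials before $g_0$. Denote by $A_l(j)$, $A_l^+$ and $\Omega_l^+$ the corresponding quantities. We have $A_l(j)=A(j-l,m)$ for $j\geqslant l$, and $A_l(j)\lesssim\lambda^{l-j}A(0,m)$ for $j\leqslant l$ by Lemma~\ref{growth}\,c). So Proposition~\ref{cut} gives
\begin{equation}\label{Al}
A_l^+\lesssim\lambda^lZ^+,\qquad\sum_{j\geqslant l}\tau^jA_l(j)\lesssim\tau^lZ^+ .
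\end{equation}
The derivatives of the weight of $f^{l*}\tT$ are controlled by $f^{l*}\Omega^+\leqslant(\Omega^+_l)_{\geqslant l}$.

Let $F'$ be the action of $f_*$ on $\cH^{k-p}$. It is adjoint to the action of $F$ on $\cH^p$, and so has the same eigenvalues. On cohomology $f^*f_*=\lambda_k\,\mathrm{id}$. Thus we can write $e'=\lambda_k^{-1}f^*(F'e')+dd^cu'(e')$, with $u'$ linear. Putting $r'_i(e')=\int dd^cu'(e')\wedge f^{i*}\tT$, we get by induction
\[
\int e'\wedge f^{l*}\tT=\int F'^le'\wedge\tT+\sum_{i=1}^lr'_i(F'^{l-i}e').
\]
Integration by parts, Lemma~\ref{future} and \eqref{Al} show that $\|r'_i\|\lesssim\tau^iZ^+$. By \eqref{deg}, $\omega^{k-p}$ has a nonzero component along the leading eigenvector of $F'$. Exactly as in Lemma~\ref{growth}\,b), we obtain a linear form $\pi'$ with $\pi'(\omega^{k-p})=1$ such that
\begin{equation}\label{G2gen}
\int e'\wedge f^{l*}\tT=\lambda^l\pi'(e')c'(\tT)+O(\tau^l\|e'\|Z^+).
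\end{equation}
This proves \eqref{G2}.

For \eqref{G3}, consider the numbers $J_t$ attached to the piece $R^l$ and the form $f^{l*}\tT$. They converge to $\langle R,f^{2l*}\tT\rangle$. By Lemma~\ref{scales}, Lemma~\ref{growth}\,c) and \eqref{Al}, the scales $t\geqslant l$ contribute $O(e^{-a_0l}\lambda^{2l}|R|Z^+)$.

For $t<l$, we use \eqref{CS} with $\Xi=\Omega+f^{l*}\Omega^+$, where $\Omega$ is the form of the original piece $R$. By \eqref{Mt} and \eqref{Al},
\[
M_t\lesssim t^{2k}\lambda^{2l}|R|Z^+,\qquad E_t(f^{l*}\Omega^+)\lesssim t^{2k}\lambda^l\tau^l|R|Z^+ .
\]
By Lemmas~\ref{beta}, \ref{future} and~\ref{growth}\,a),
\[
E_t(\Omega)\lesssim t^{2k}A_l^+\int_YW\,\Omega\wedge(\Omega+\sigma^*\omega_l)^{p-1}\wedge\Gamma\lesssim t^{2k}\lambda^l\tau^l|R|Z^+ .
\]
Hence $|J_{t+1}-J_t|\lesssim t^{2k}(\tau/\lambda)^{l/2}\lambda^{2l}|R|Z^+$.

None of these last bounds uses the restriction to $N_t$. They therefore also apply, with $t=1$, when we replace $\Delta_1$ by the harmonic form in its class, since the two differ by a fixed smooth exact form. Let $(e_i)$ and $(e_i')$ be dual bases of $\cH^p$ and $\cH^{k-p}$. By the K\"unneth formula, the harmonic form gives
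\[
\sum_i\langle R,f^{l*}e_i\rangle\int e_i'\wedge f^{l*}\tT .
\]
Lemma~\ref{growth}\,b) and \eqref{G2gen} now yield \eqref{G3}, with $\kappa_0=\sum_i\pi(e_i)\pi'(e'_i)$. Finally, apply \eqref{G3} to $R=(X,\mathrm{id},1,\omega,\omega^{k-p})$ and $\tT=\omega^p$. By \eqref{deg}, $\kappa_0>0$.
\end{proof}

\section{Topological Pressure and Exact Exponential Growth}\label{spressure}

In this section we identify the growth rate of $Z_n$, and then show that weighted volumes are multiplicative up to a constant, for all sequences of potentials close to $g$.

\subsection{Weighted volumes and pressure}

Let $B_n(x,r)$ be the set of points whose orbit stays $r$-close to that of $x$ at times $0,\dots,n$, and let $\mathrm{vol}_n=(\sum_{j=0}^n\omega_j)^k$. We use two classical estimates. Gromov \cite{Gr1} showed that for every $r>0$ there is $c_r>0$ with
\begin{equation}\label{gromov}
\mathrm{vol}_n(B_n(x,r))\geqslant c_r\quad\text{for all }x,n .
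\end{equation}
By Yomdin's theorem \cite{Yo,Gr2}, for every $s>0$ there are $r,C>0$ with
\begin{equation}\label{yomdin}
\mathrm{vol}_n(B_n(x,r))\leqslant Ce^{sn}\quad\text{for all }x,n .
\end{equation}

\begin{lemma}\label{graph}
For every admissible sequence,
\[
\int\exp\Big(\sum_{j<n}g_j\circ f^j\Big)\,\mathrm{vol}_n\lesssim(n+1)^k\max_{0\leqslant a\leqslant b\leqslant n}\rho^{\,n-(b-a)}Z(a,b).
\]
Moreover, $\limsup_n\frac1n\log Z_n=P$.
\end{lemma}

\begin{proof}
Consider a term $\omega_{j_1}\wedge\dots\wedge\omega_{j_k}$ of $\mathrm{vol}_n$, with $j_1\geqslant\dots\geqslant j_k$. Let $b=j_p$ and $a=j_{p+1}$, with $a=0$ if $p=k$. Discard the weights outside $[a,b)$. Let $\Gamma$ be the product of the last $k-p$ factors, and $R_0=(X,f^a,1,\omega_a,\Gamma)$. Then $|R_0|\lesssim\tau^a$ by Lemma~\ref{mixed}. Lemma~\ref{past} and Proposition~\ref{cut} give
\[
|R_0(a,b)|\lesssim\tau^a\max_i\rho^iZ^+(a,b-i).
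\]
By Lemma~\ref{growth}\,a), the integral of our term is $O(\tau^{n-b}|R_0(a,b)|)$. Summing over the terms proves the inequality.

Recall that $P$ is also the growth rate of the sums $\sum e^{S_ng(x)}$ over $(n,r)$-separated or spanning sets, in the limit $r\to0$, and that $S_ng$ oscillates by $O(nr^\vartheta)$ on $B_n(x,r)$. Thus \eqref{yomdin} gives $\limsup\frac1n\log Z_n\leqslant P$. By \eqref{gromov} and the inequality just proved, $P\leqslant\max(\log\rho,\limsup\frac1n\log Z_n)$. Since $\log\rho<P$, we are done.
\end{proof}

\subsection{Supermultiplicativity}

Let $K\geqslant1$. We say that $[a,b]$ is \emph{$K$-forward} if $Z(a,b-i)\leqslant K\rho_1^{-i}Z(a,b)$ for $0\leqslant i\leqslant b-a$. It is \emph{$K$-backward} if $Z(a+i,b)\leqslant K\rho_1^{-i}Z(a,b)$ for the same $i$. These conditions play the role of small singular pressure in \cite{Car}.

\begin{lemma}[Supermultiplicativity]\label{super}
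For every $K$ there are $L\geqslant1$ and $c>0$ with the following property, for all admissible sequences. If $[a,b]$ is $K$-forward, $[b+L,d]$ is $K$-backward, and both have length at least $L$, then $Z(a,d)\geqslant c\,Z(a,b)Z(b+L,d)$.
\end{lemma}

\begin{proof}
Let $[a,b]$ be $K$-forward and $i\leqslant b-a$. By Lemma~\ref{past}, the piece $R=R(a,b-i)$ has size $O(K\rho_1^{-i}Z(a,b))$. Since $g_j\leqslant0$, Lemma~\ref{growth}\,b) gives
\[
Z(a,b)\leqslant C\langle R,\omega_i^p\rangle\leqslant C\lambda^ic(R)+C'K(\tau/\rho_1)^iZ(a,b).
\]
For a large $i$, depending only on $K$, the last term is at most $Z(a,b)/2$. So $c(R)\asymp|R|\asymp Z(a,b)$, with constants depending on $K$.

In the same way, let $[b',d]$ be $K$-backward, and let $\tT$ be a regularization of $\Theta(b'+i,d)$. For $i$ large, \eqref{G2} gives $c'(\tT)\asymp Z^+(b'+i,d)\asymp Z(b',d)$. We fix one $i$ that works in both cases.

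By \eqref{G3}, there is $l\geqslant2i$, depending only on $K$, such that $\langle R,f^{2l*}\tT\rangle\geqslant c\,Z(a,b)Z(b',d)$. Take $L=2l-2i$ and $b'=b+L$. The pairing is then comparable to $Z(a,d)$, since only $2l$ weights are missing from it.
\end{proof}

\begin{lemma}\label{good}
There are $\eta>0$ and $K\geqslant1$ such that, for every admissible sequence with $\sup_j\|g_j-g\|_\infty\leqslant\eta$, all intervals are $K$-forward and $K$-backward.
\end{lemma}

\begin{proof}
Let $L$ and $c$ be given by Lemma~\ref{super} for $K=1$. By Lemma~\ref{graph}, the sequence $Z_m\rho_2^{-m}$ is unbounded. So we can choose $m>L$ at which it exceeds all its earlier values, and so large that
\[
cZ_m>2\rho_1^{m+L},\qquad Z_m\rho_1^{-m}>2\max_{j\leqslant L}Z_j\rho_1^{-j}.
\]
For the constant sequence $g$, intervals of length $m$ are then $1$-forward and $1$-backward. Choose $\eta$ with $e^{2\eta m}\leqslant2$.

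Fix $a$, and call $n$ a \emph{record} if $[a,n]$ is $1$-forward. This means that $Z(a,n)\rho_1^{-n}$ is at least as large as all its earlier values. By the second inequality above, there is a record in $(a+L,a+m]$. Now let $n\geqslant a+L$ be a record. Apply Lemma~\ref{super} to the sequence in which $g_j$ is replaced by $g$ for $j\geqslant n+L$, and then restore the original potentials. We get
\[
Z(a,n+L+m)\geqslant c\,e^{-\eta m}Z(a,n)Z_m>\rho_1^{L+m}Z(a,n).
\]
So there is another record in $(n,n+L+m]$, and the records have bounded gaps.

Since $\omega_1\lesssim\omega$, we have $Z(a,b+1)\lesssim Z(a,b)$. Given $b\geqslant a$, let $n$ be the first record after $b$. For $a\leqslant j\leqslant b$,
\[
Z(a,j)\leqslant\rho_1^{j-n}Z(a,n)\lesssim\rho_1^{j-b}Z(a,b).
\]
Thus all intervals are $K$-forward for some fixed $K$.

Next fix $b$. The same argument, with the constant sequence placed on the left, shows that the times $n\leqslant b$ for which $[n,b]$ is $1$-backward have bounded gaps. Since $\omega_1\lesssim\omega$,
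\[
Z(a-1,b)\gtrsim\int f^*\big(\omega^{k-p}\wedge\Theta(a,b)\big)\geqslant Z(a,b).
\]
Given $a\leqslant b$, let $n\geqslant a$ be the first such time. Then $Z(a,b)\gtrsim Z(j,b)$ for $a\leqslant j\leqslant n$, and $Z(a,b)\gtrsim Z(n,b)\geqslant\rho_1^{j-n}Z(j,b)$ for $n\leqslant j\leqslant b$. So all intervals are $K$-backward, after increasing $K$.
\end{proof}

\begin{proposition}[Exact Exponential Growth]\label{exact}
For every admissible sequence with $\sup_j\|g_j-g\|_\infty\leqslant\eta$, and all $a\leqslant b\leqslant d$,
\begin{gather}
Z(a,d)\asymp Z(a,b)\,Z(b,d),\label{mult}\\
\int\exp\Big(\sum_{j<n}g_j\circ f^j\Big)\,\mathrm{vol}_n\lesssim(n+1)^kZ(0,n).\label{volZ}
\end{gather}
In particular, $Z_n\asymp e^{nP}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{good} we have $Z^\pm\asymp Z$, so Proposition~\ref{cut} gives the upper bound in \eqref{mult}. Let $L$ be given by Lemma~\ref{super} for the constant $K$ of Lemma~\ref{good}. If $b-a\geqslant L$ and $d-b\geqslant2L$, then
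\[
Z(a,d)\gtrsim Z(a,b)Z(b+L,d)\gtrsim Z(a,b)Z(b,d),
\]
where the last step uses the upper bound. Otherwise, one of the factors in \eqref{mult} is bounded, and the other is $O(Z(a,d))$ by Lemma~\ref{good}. This proves \eqref{mult}.

The bound \eqref{volZ} follows from Lemmas~\ref{graph} and~\ref{good}. Finally, for some $C$, the sequence $CZ_n$ is submultiplicative and $Z_n/C$ is supermultiplicative. By Fekete's lemma and Lemma~\ref{graph}, $Z_n/C\leqslant e^{nP}\leqslant CZ_n$.
\end{proof}

\section{The measure $\mu_g$}\label{smeasure}

We now prove uniqueness and K-mixing together, by working with the product map $\hat f=f\times f$ and the potential $\hat g(x,x')=g(x)+g(x')$, whose pressure is $2P$.

\subsection{Differentiability of the pressure}

Fix a smooth function $\psi$ on $X\times X$, and write $m_n=\omega^{k-p}\wedge\omega_n^p$. For a sequence of real numbers $(t_j)$, put
\[
\cZ(a,b)=\int_{X\times X}\exp\Big(\sum_{a\leqslant j<b}(\hat g+t_j\psi)\circ\hat f^{j-a}\Big)\,m_{b-a}\otimes m_{b-a}.
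\]
We write $\cZ_n(t)$ for $\cZ(0,n)$ when $t_j=t$ for all $j$.

Choose $t_0>0$ so that, for $|t_j|\leqslant t_0$ and arbitrary points $x_j$, both $g+t_j\psi(\cdot,x_j)$ and $g+t_j\psi(x_j,\cdot)$ are admissible sequences within $\eta$ of $g$. With the second variable fixed, \eqref{mult} cuts the integral in the first variable into a product of two integrals. With the two new variables fixed, it then cuts the integral in the second variable. Hence
\begin{equation}\label{prod}
\cZ(a,d)\asymp\cZ(a,b)\,\cZ(b,d)\qquad\text{whenever }\sup_j|t_j|\leqslant t_0 .
\end{equation}
By Fekete's lemma, $\cZ_n(t)\asymp e^{nQ(t)}$ for some number $Q(t)$, uniformly in $|t|\leqslant t_0$. The function $Q$ is convex by H\"older's inequality, and $Q(0)=2P$.

Applying \eqref{volZ} in each variable in turn gives
\[
\int e^{S_n(\hat g+t\psi)}\,\mathrm{vol}_n\otimes\mathrm{vol}_n\lesssim(n+1)^{2k}\cZ_n(t).
\]
Bowen balls for $\hat f$ are products of Bowen balls for $f$. So \eqref{gromov} shows, as in Lemma~\ref{graph}, that
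\begin{equation}\label{QP}
Q(t)\geqslant P_{\hat f}(\hat g+t\psi).
\end{equation}

\begin{proposition}\label{diff}
The function $Q$ is differentiable at $0$.
\end{proposition}

\begin{proof}
Let $\alpha_-\leqslant\alpha_+$ be its one-sided derivatives at $0$, and suppose that $\alpha_-<\alpha_+$. Fix an integer $N\geqslant2$. Let $\nu_n$ be the probability measure proportional to $e^{S_{Nn}\hat g}\,m_{Nn}\otimes m_{Nn}$, and consider the block averages
\[
X_r=\frac1n\sum_{rn\leqslant j<(r+1)n}\psi\circ\hat f^j,\qquad0\leqslant r<N .
\]
Along a subsequence of $n$, their joint law under $\nu_n$ converges to a compactly supported probability measure $\nu$ on $\mathbb R^N$.

Let $s>0$. Use \eqref{prod} twice, with $t_j=s/n$ on the $r$-th block and $t_j=0$ elsewhere. Since $n(Q(s/n)-Q(0))\to s\alpha_+$, we get $\int e^{sX_r}d\nu\leqslant Ce^{s\alpha_+}$, with $C$ independent of $s$. Thus $X_r\leqslant\alpha_+$ almost surely for $\nu$. Likewise, $X_r\geqslant\alpha_-$ almost surely.

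Now let $0<i<N$. Take $t_j=s/n$ on the first $i$ blocks and $t_j=-s/n$ on the others. A single application of \eqref{prod} gives, in the limit,
\[
\int\exp\Big(s\sum_{r<i}(X_r-\alpha_+)-s\sum_{r\geqslant i}(X_r-\alpha_-)\Big)\,d\nu\geqslant c,
\]
where $c>0$ does not depend on $s$, $i$ or $N$. The exponent is almost surely nonpositive. Letting $s\to\infty$, we find that $\nu$ has an atom of mass at least $c$ at the point whose first $i$ coordinates are $\alpha_+$ and whose other coordinates are $\alpha_-$. These $N-1$ points are distinct, which is absurd for $N>1+1/c$.
\end{proof}

\subsection{Uniqueness of the equilibrium state -- K-mixing}

\begin{proposition}\label{unique}
Items {\rm(ii)}, {\rm(iii)} and {\rm(iv)} of Theorem~\ref{main} hold.
\end{proposition}

\begin{proof}
Let $\hat\mu$ be an equilibrium state of $\hat g$ for $\hat f$. By \eqref{QP}, $Q(t)\geqslant Q(0)+t\int\psi\,d\hat\mu$ for $|t|\leqslant t_0$. Proposition~\ref{diff} forces $\int\psi\,d\hat\mu=Q'(0)$. As $\psi$ is arbitrary, $\hat\mu$ is unique. The potential $g$ has an equilibrium state by \cite{Ne}, and for any such state $\mu$ the product $\mu\otimes\mu$ is an equilibrium state of $\hat g$. This proves (ii).

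For (iii) we follow \cite{Le}. Form the relatively independent self-joining of the natural extension of $\mu_g$ over its Pinsker factor. Since this factor has zero entropy, the joining has entropy $2h_{\mu_g}(f)$. It is the natural extension of its projection to $X\times X$, which is therefore an equilibrium state of $\hat g$, hence equal to $\mu_g\otimes\mu_g$. So the joining is the product measure, and the Pinsker factor is trivial.

For (iv), take $\psi$ depending only on the first variable, so that $Q'(0)=\int\psi\,d\mu_g$. Under the probability measure $e^{S_ng}m_n/Z_n$, the mean of $e^{tS_n\psi}$ is $\cZ_n(t)/\cZ_n(0)\asymp e^{n(Q(t)-Q(0))}$. By Chebyshev's inequality, for each $s>0$ the set where $|S_n\psi/n-Q'(0)|>s$ has exponentially small measure. So the mean of $S_n\psi/n$ tends to $\int\psi\,d\mu_g$.
\end{proof}

\begin{remark}\label{sharp}
The strict inequalities in Corollary~\ref{corPk} cannot be relaxed. Let $f=[z_0^d:\dots:z_k^d]$. Each ergodic measure lives on one of the disjoint tori
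\[
\mathbb T_I=\{|z_i|=1\text{ for }i\in I,\ z_i=0\text{ for }i\notin I\},
\]
and then has entropy at most $(|I|-1)\log d$. Choose a smooth $g$ with $0\leqslant g\leqslant\log d$, equal to $0$ on $\mathbb T_{\{0,\dots,k\}}$ and to $\log d$ on $\mathbb T_{\{1,\dots,k\}}$. Then $P(g)=k\log d$, so $P(g)-\sup g=(k-1)\log d$ and $\sup g-\inf g=\log d$. The Haar measures of these two tori are both equilibrium states.
\end{remark}

\begin{remark}
If $f$ is an automorphism, then $\mu_g$ is Bernoulli. Indeed, $h_{\mu_g}(f)\geqslant P(g)-\sup g>\log\lambda_q$ for all $q\neq p$, so $\mu_g$ has no zero Lyapunov exponent by De Th\'elin's theorem \cite{dT}. By the coding of Ben Ovadia \cite{BO} and the theorem of Sarig \cite{Sa}, an ergodic hyperbolic equilibrium state of a H\"older potential for a smooth diffeomorphism is isomorphic to the product of a Bernoulli scheme and a finite rotation. K-mixing rules out the rotation.
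\end{remark}

\end{document}
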